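\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\sm}{\setminus}
\newcommand{\dr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ms}{\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{The F. and M. Riesz theorem for continua in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of F. and M. Riesz, Lavrentiev, McMillan and Makarov describe harmonic measure on an arbitrary planar continuum. The theory of absolute continuity in higher co-dimension, by contrast, has relied on Ahlfors regularity of the boundary.

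We prove that for $2<p<3$ the $p$-harmonic measure of \emph{every} continuum in $\R^3$ is absolutely continuous with respect to $\H^1$, with a scale invariant estimate whose constant depends only on $p$. The measure is equivalent to $\H^1$ on the set of tangent points, and outside this set it vanishes on all sets of $\sigma$-finite length. On a uniformly non-flat continuum its dimension exceeds $1$. In particular, on any rectifiable curve it is equivalent to length, with a density in $L^{1/(p-2)}$. The proof rests on a local Gauss--Bonnet inequality for the level surfaces of the Green function.

\ms\noindent
{\sc R\'esum\'e.}
Pour $2<p<3$, la mesure $p$-harmonique de tout continu de $\R^3$ est absolument continue par rapport \`a $\H^1$. Elle est \'equivalente \`a $\H^1$ sur l'ensemble des points de tangence et, hors de cet ensemble, ne charge aucun ensemble de longueur $\sigma$-finie.
\end{abstract}

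\maketitle

\noindent{\bf Key words/Mots cl\'es.} $p$-harmonic measure, higher co-dimension, F. and M. Riesz theorem, rectifiability, Gauss--Bonnet formula.

\tableofcontents

\section{Introduction}

\subsection{History and motivation}

In a simply connected planar domain, harmonic measure is understood without any regularity assumption. When the boundary is a rectifiable curve, harmonic measure and length have the same null sets. This is the theorem of F. and M. Riesz, which Lavrentiev made quantitative. For a general boundary, results of McMillan, Makarov and Pommerenke split harmonic measure into two parts. One is equivalent to length on the set of cone points, and the other is carried by a set of zero length. The dimension is always $1$. See \cite{GM} for these results, and \cite{BJ} for a local version of the F. and M. Riesz theorem and for the role of connectedness.

For boundaries of co-dimension one in $\R^n$, $n\ge3$, finite area no longer implies absolute continuity \cite{Zi,Wu}. Positive results, starting with Dahlberg's theorem on Lipschitz domains \cite{Da}, need quantitative geometric assumptions. The converse holds in general: absolute continuity on a set of finite area forces rectifiability \cite{AH}.

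Harmonic functions do not detect a curve in $\R^3$. David, Feneuil and Mayboroda \cite{DFM} replaced the Laplacian by $-\diver D^{d+1-n}\nabla$, where $D$ is a regularized distance to the $d$-dimensional boundary, and proved Dahlberg's theorem for Lipschitz graphs with small constant and $d<n-1$. David and Mayboroda \cite{DM} and Feneuil \cite{Fe} extended this to uniformly rectifiable sets. The converse fails for a special choice of $D$, by \cite{DEM}. All these results assume that the boundary is Ahlfors regular, and $D$ is built from an Ahlfors regular measure. They do not apply to a general rectifiable curve, let alone to a general continuum.

There is also an operator that detects curves in $\R^3$ and does not depend on the boundary, namely the $p$-Laplacian with $p>2$. Lewis and Nystr\"om \cite{LN} studied it near low-dimensional Reifenberg flat sets. The introduction of \cite{DFM} raises the conjecture that, for a suitable $p$, the associated measure is absolutely continuous in higher co-dimension. In the plane, estimates of Makarov type for this measure were obtained in \cite{BL,LNP,Le2}; for $1<p<2$ they give absolute continuity with respect to a gauge slightly larger than $r$. Upper bounds for the dimension in co-dimension one are in \cite{LNV}.

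\emph{We show here that for $2<p<3$ the whole planar theory has a counterpart for arbitrary continua in $\R^3$.} This proves the conjecture above for curves in space, with no assumption of flatness, Ahlfors regularity or finite length, and it includes the converse. In one respect the outcome is better than for planar harmonic measure: there is never a singular part.

\subsection{Main results. Absolute continuity}

Throughout the paper
\begin{equation}\label{defq}
2<p<3,\qquad q=\frac1{p-2}>1,\qquad\text{so that}\quad (p-1)q=q+1,\quad (3-p)q=q-1 .
\end{equation}
Let $O\subset\R^3$ be open and let $u:O\to[0,\infty)$ be continuous. Set $\Gamma=\{u=0\}$ and $\Omega=O\sm\Gamma$.

\begin{definition}\label{adm}
We call $u$ {\bf admissible} in $O$ if $\diver(|\nabla u|^{p-2}\nabla u)=0$ weakly in $\Omega$, and no nonempty compact subset of $\Gamma$ is relatively open in $\Gamma$.
\end{definition}

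The second condition holds when $\Gamma$ has no compact connected component. The main example is the Green function of a continuum, that is, of a compact connected set with more than one point. We extend it by zero, and the pole may be finite or at infinity. It is admissible in every small ball centered on the continuum.

An admissible function is a subsolution in $W^{1,p}_{loc}(O)$. Hence there is a Radon measure $\omega=\omega_u$, supported in $\Gamma$, such that
\begin{equation}\label{riesz}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=-\int\varphi\,d\omega\quad\text{for }\varphi\in C_0^\infty(O);
\end{equation}
see \cite[Chapters 7 and 21]{HKM}. As in \cite{BL,LN}, we call $\omega$ the {\bf $p$-harmonic measure} associated to $u$. For the Green function with pole at infinity it is the $p$-equilibrium measure. We write
\[
\theta(x,r)=\frac{\omega(B(x,r))}r,\qquad
\H^1_\infty(E)=\inf\Big\{\sum_j\diam E_j:\ E\subset\bigcup_jE_j\Big\}.
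\]

\begin{theorem}\label{TA}
Let $u$ be admissible in $O$, $x\in\Gamma$, and $B(x,10r)\subset O$. Then every Borel set $E\subset B(x,r)$ satisfies
\begin{equation}\label{content}
\omega(E)\le C\Big(\frac{\H^1_\infty(E)}r\Big)^{3-p}\omega(B(x,10r)),
\end{equation}
where $C$ depends only on $p$. In particular $\omega\ll\H^1$.
\end{theorem}

If $E$ is a union of balls of radii $r_i$, the usual capacity estimate bounds $\omega(E)$ in terms of $\sum r_i^{3-p}$. The theorem replaces this by $(\sum r_i)^{3-p}$. The topological assumption cannot be dropped, since a self-similar Cantor set of dimension between $3-p$ and $1$ has positive $p$-capacity and zero length.

\subsection{Main results. Rectifiability and dimension}

A point $x\in\Gamma$ is a {\bf tangent point} if there is a line $\ell\ni x$ such that $\dist(y,\ell)=o(|y-x|)$ as $y\to x$ in $\Gamma$. Let $T$ be the set of tangent points. It is a Borel set, contained in a countable union of Lipschitz graphs.

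\begin{theorem}\label{TB}
Let $u$ be admissible in $O$.
\begin{enumerate}
\item The measures $\omega|_T$ and $\H^1|_T$ are mutually absolutely continuous. The density $k=d\omega|_T/d\H^1|_T$ satisfies
\begin{equation}\label{RH}
\Big(\frac1r\int_{T\cap B(x,r)}k^q\,d\H^1\Big)^{1/q}\le C\,\frac{\omega(B(x,10r))}r
\end{equation}
whenever $x\in\Gamma$ and $B(x,10r)\subset O$, with $C$ depending only on $p$.
\item If $E$ is a Borel set of $\sigma$-finite $\H^1$ measure, then $\omega(E\sm T)=0$.
\end{enumerate}
\end{theorem}

The second part is the free boundary statement: the restriction of $\omega$ to a set of finite length is always rectifiable. The first part contains the following.

\begin{corollary}[F. and M. Riesz theorem in $\R^3$]\label{FMR}
Let $\Gamma\subset\R^3$ be a continuum with $\H^1(\Gamma)<\infty$. Let $u$ be continuous in a neighborhood of $\Gamma$, zero on $\Gamma$, and positive and $p$-harmonic elsewhere. Then $\omega$ and $\H^1|_\Gamma$ are mutually absolutely continuous, and the density lies in $L^{1/(p-2)}(\H^1|_\Gamma)$.
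\end{corollary}

On a Lipschitz graph, \eqref{RH} is a reverse H\"older inequality whose exponent does not depend on the Lipschitz constant. Dahlberg's exponent $2$ corresponds to $p=5/2$.

Theorem \ref{TA} says that $\omega$ has dimension at least $1$. Equality need not hold, in contrast with Makarov's theorem. Set
\[
\beta(x,r)=\frac1r\,\inf_{\ell}\ \sup_{y\in\Gamma\cap B(x,r)}\dist(y,\ell),
\]
where the infimum is taken over all lines.

\begin{theorem}\label{TC}
For each $\beta_0>0$ there is $\eps=\eps(p,\beta_0)>0$ with the following property. Let $u\ge0$ be continuous in $O$ and $p$-harmonic in $\{u>0\}$. Suppose that $\Gamma=\{u=0\}$ is a continuum and that $\beta(x,r)\ge\beta_0$ for all $x\in\Gamma$ and all $r$ below some $r_0>0$. Then $\omega\ll\H^{1+\eps}$.
\end{theorem}

\subsection{A square function estimate from the Gauss--Bonnet formula}

In $\Omega$ set
\begin{equation}\label{defD}
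D=\frac{u^{q+1}}{q+1},\qquad g=|\nabla D|=u^q|\nabla u| .
\end{equation}
By \eqref{defq},
\begin{equation}\label{eqD}
\diver\big(D^{-1}|\nabla D|^{p-2}\nabla D\big)=0\quad\text{in }\Omega .
\end{equation}
The distance to a line solves this equation, and $D^{-1}$ is the weight of \cite{DFM} for $n=3$ and $d=1$. We regard $D$ as a regularized distance that is determined by $u$ alone. As in \cite{DEM}, we measure flatness through the oscillation of $|\nabla D|$. For Borel sets $F\subset O$ let
\begin{equation}\label{defE}
\E(F)=\int_{F\cap\Omega\cap\{\nabla u\ne0\}}\frac{|\nabla g|^2}g\,dx .
\end{equation}
All the results above follow from the next one.

\begin{theorem}\label{TD}
Let $u$ be admissible in $O$, $x\in\Gamma$, and $B(x,10r)\subset O$. Let $B(x_i,2r_i)$ be disjoint balls contained in $B(x,2r)$. Then
\begin{equation}\label{packing}
\E(B(x,2r))+\sum_ir_i\,\theta(x_i,r_i)^q\le C\,r\,\theta(x,10r)^q,
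\end{equation}
where $C$ depends only on $p$.
\end{theorem}

Here is the idea. By Bochner's formula, the integrand in \eqref{defE} is bounded by a divergence plus $2gK$, where $K$ is the Gauss curvature of the level surfaces of $u$. The curvature is positive near the tips of $\Gamma$, where $\omega$ tends to concentrate, and negative near branch points. When $\Gamma$ is connected, the Gauss--Bonnet formula says that the tips cannot outweigh the branch points.

The combination of the formulas of Bochner and Gauss--Bonnet on level sets comes from the study of scalar curvature. It is due to Stern \cite{St}. It was applied to Green functions in \cite{MW,AMO}, and to $p$-harmonic functions in \cite{AMMO,CCLT}, whose way of treating critical points by regularization we follow. Those papers integrate over entire level sets, and obtain monotone quantities. A bound on each entire level set does not suffice for absolute continuity, because $\omega$ may concentrate at different levels in different places. We therefore localize the Gauss--Bonnet formula. This lets us use any weight $\phi(x,u)$ that is concave in $u$, and such a weight can stop the argument at a different level in each ball $B(x_i,r_i)$.

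The proof uses that level sets are two-dimensional and that $p<3$. We obtain nothing for $p\ge3$, for continua in $\R^n$ with $n\ge4$, or for the linear operators of \cite{DFM}. For $p\le2$, rectifiable curves in $\R^3$ have zero $p$-capacity.

\subsection{Organization of the paper}

Section \ref{S2} contains elementary estimates for admissible functions. In Section \ref{S3} we prove the local Gauss--Bonnet inequality and the weighted inequality that it yields. Theorem \ref{TD} is proved in Section \ref{S4}. Theorems \ref{TA}, \ref{TB} and \ref{TC} are deduced from it in Sections \ref{S5}, \ref{S6} and \ref{S7}.

The letters $C$ and $c$ denote positive constants that depend only on $p$, unless we say otherwise. Balls are open.

\section{Basic estimates for admissible functions}\label{S2}

We use freely the maximum principle and the Harnack inequality \cite{HKM}, the interior $C^{1,\gamma}$ estimates \cite{DiB,Le1,To}, and the resulting smoothness of $p$-harmonic functions where their gradient does not vanish. The lemmas of this section are standard in substance. We prove them because no regularity of $\Gamma$ is available.

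Admissibility passes to open subsets. If $w(y)=u(x+ry)/t$, then $w$ is admissible and
\begin{equation}\label{scaling}
\omega_w(F)=t^{1-p}r^{p-3}\omega_u(x+rF),\qquad \E_w(F)=t^{-q-1}\E_u(x+rF).
\end{equation}
Fix $\zeta\in C_0^\infty(B(0,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,1)$. Write $f=|\nabla u|$.

\begin{lemma}\label{Ltop}
Let $u$ be admissible in $O$. If $x\in\Gamma$ and $\overline B(x,\rho)\subset O$, then $\dr B(x,\rho)$ meets $\Gamma$. Moreover $(u-\tau)_+$ is admissible for every $\tau>0$.
\end{lemma}

\begin{proof}
If the sphere missed $\Gamma$, then $\Gamma\cap B(x,\rho)$ would be nonempty, compact and relatively open.

Next suppose that $F$ is a nonempty, compact, relatively open subset of $\{u\le\tau\}$. Then $F\cap\Gamma$ is compact and relatively open in $\Gamma$, so it is empty. Hence a small neighborhood $V$ of $F$ satisfies $\overline V\subset\Omega$ and $u>\tau$ on $\dr V$. The minimum principle gives $u>\tau$ on $F$, a contradiction.
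\end{proof}

\begin{lemma}\label{Ltest}
Let $u$ be admissible in $B(0,2)$ and set $m=\int\zeta^4d\omega$. Then
\begin{align}
\int_{\{u<t\}}\zeta^4f^p&\le C(tm+t^p)\quad\text{for }t>0,\label{ta}\\
m&\le C\int_{\{1/4<u<1/2\}}\zeta^4f^p+C,\label{tb}\\
m^{1/(p-1)}+\Big(\int\zeta^4f^p\Big)^{1/p}&\le C\sup_{B(0,2)}u .\label{tc}
\end{align}
\end{lemma}

\begin{proof}
By mollification, \eqref{riesz} holds for continuous, compactly supported $\varphi\in W^{1,p}$. Take $\varphi=\zeta^4\psi(u)$ with $\psi$ Lipschitz and piecewise $C^1$. Since $u=0$ on $\supp\omega$,
\begin{equation}\label{test}
\psi(0)\,m=-\int\zeta^4\psi'(u)f^p-4\int\zeta^3\psi(u)f^{p-2}\nabla u\cdot\nabla\zeta .
\end{equation}
Note that $\zeta^3\le\zeta^{4(p-1)/p}$. The choice $\psi(s)=(t-s)_+$ and Young's inequality give \eqref{ta}.

Next let $\psi$ equal $1$ on $[0,1/4]$, vanish on $[1/2,\infty)$, and be affine in between. By H\"older's inequality and \eqref{ta}, the last term of \eqref{test} is at most $C(m+1)^{(p-1)/p}$ in absolute value. This gives \eqref{tb}.

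Finally, $\psi(s)=s$ bounds $\int\zeta^4f^p$ as in \eqref{tc}, and then $\psi=1$ bounds $m$.
\end{proof}

\begin{lemma}\label{Lholder}
If $u$ is admissible in $B(0,2)$ and $u(0)=0$, then
\[
\sup_{B(0,1/2)}u\le(1-c)\sup_{B(0,2)}u .
\]
\end{lemma}

\begin{proof}
Assume that $\sup_{B(0,2)}u=1$, and set $w=1+\sigma-u$ with $\sigma>0$. Apply \eqref{test} with $\psi(s)=(1+\sigma-s)^{1-p}$ on $[0,1]$. Since $\psi(0)m\ge0$, Young's inequality gives $\int_{B(0,1)}|\nabla\log w|^p\le C$. Hence, for some $\rho\in(1/2,1)$, the restriction of $\log w$ to $\dr B(0,\rho)$ has a gradient of norm at most $C$ in $L^p$. As $p>2$, Morrey's inequality bounds the oscillation of $\log w$ on this sphere by $C$. The sphere meets $\Gamma$, so $w\ge c$ on it. Let $\sigma\to0$ and use the maximum principle.
\end{proof}

\begin{lemma}\label{Lcomp}
Let $u_j$ be admissible and locally uniformly bounded in $O$. Then a subsequence converges locally uniformly to a function $u\ge0$ that is $p$-harmonic in $\{u>0\}$. The convergence holds in $C^\infty_{loc}(\{u>0,\ \nabla u\ne0\})$, and $\omega_{u_j}\to\omega_u$ weakly, where $\omega_u$ is given by \eqref{riesz}.
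\end{lemma}

\begin{proof}
Iterating Lemma \ref{Lholder} gives $u_j\le C\dist(\cdot,\{u_j=0\})^\gamma$ locally, with $\gamma>0$ and $C$ independent of $j$. With the interior estimates this gives equicontinuity. It also gives convergence in $C^1_{loc}(\{u>0\})$ along a subsequence. Near a point where $\nabla u\ne0$ the equations are uniformly elliptic, so the convergence is smooth there.

By \eqref{tc}, $\nabla u_j$ is bounded in $L^p_{loc}$. By \eqref{ta} and \eqref{tc}, it tends to $0$ in $L^p$ on compact subsets of $\{u=0\}$. Thus $|\nabla u_j|^{p-2}\nabla u_j\to|\nabla u|^{p-2}\nabla u$ in $L^1_{loc}(O)$, and the measures converge.
\end{proof}

The next estimate goes back to \cite{EL}; see also \cite{KZ}.

\begin{lemma}\label{Llower}
If $u$ is admissible in $O$, $x\in\Gamma$ and $\overline B(x,2r)\subset O$, then
\[
\sup_{B(x,r)}u^{p-1}\le Cr^{p-3}\omega(B(x,2r)).
\]
\end{lemma}

\begin{proof}
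Assume that $x=0$, $r=1$, and that $u$ does not vanish identically on $B(0,1)$. Let $N\ge1$ be large. Choose $y$ that maximizes $(2-|y|)^Nu(y)$ on $\overline B(0,2)$, and set $\rho=2-|y|$. Then $u\le2^Nu(y)$ on $B(y,\rho/2)$.

The ball $B(y,\rho/4)$ meets $\Gamma$. Otherwise $|y|\ge\rho/4$, and Harnack's inequality gives $u(y')\ge cu(y)$ at the point $y'=y-\rho y/(8|y|)$. By maximality $c\,(9/8)^N\le1$, which is false once $N=N(p)$ is large.

We claim that $\rho^{3-p}u(y)^{p-1}\le C\omega(B(y,\rho/2))$. If there is no such constant, rescaling produces admissible functions $u_j\le2^N$ in $B(0,2)$ such that $u_j(0)=1$, $u_j$ vanishes somewhere in $B(0,1)$, and $\omega_{u_j}(B(0,2))\to0$. The limit given by Lemma \ref{Lcomp} is nonnegative and $p$-harmonic in all of $B(0,2)$. It has a zero and equals $1$ at the origin, which contradicts Harnack's inequality.

Therefore $\sup_{B(0,1)}u\le\rho^Nu(y)\le C\omega(B(0,2))^{1/(p-1)}$, since $\rho\le2$ and $N\ge1>(3-p)/(p-1)$.
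\end{proof}

\section{The Gauss--Bonnet formula on level surfaces}\label{S3}

\subsection{A local inequality for surfaces}

For a surface with unit normal $\nu$ we denote by $A$, $H$ and $K$ the second fundamental form, its trace and its determinant. Thus $2K=H^2-|A|^2$. The tangential part of the gradient is written $\nabla^T$.

\begin{lemma}\label{LGB}
Let $\Sigma\subset\R^3$ be a smooth embedded oriented surface, without boundary and with no compact connected component. Let $\psi\ge0$ be a smooth function on $\R^3$ such that $\Sigma\cap\supp\psi$ is compact. Then
\[
\int_\Sigma\psi K\le\int_\Sigma\big(4|\nabla\psi||A|+2|\nabla^2\psi|\big).
\]
\end{lemma}

\begin{proof}
By Sard's theorem, $U_s=\Sigma\cap\{\psi\ge s\}$ is a compact surface with smooth boundary for almost every $s>0$. Each component of $U_s$ has nonempty boundary, since otherwise it would be a compact component of $\Sigma$. So the Euler characteristic of $U_s$ is at most the number of its boundary curves.

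Let $\vec\kappa$ be the curvature vector of $\dr U_s$ in $\R^3$. By Fenchel's theorem, each boundary curve has total curvature at least $2\pi$. The geodesic curvature is at most $|\vec\kappa|$ in absolute value. Hence the Gauss--Bonnet formula gives
\begin{equation}\label{GBs}
\int_{U_s}K\le2\int_{\dr U_s}|\vec\kappa| .
\end{equation}

Let $\xi$ be the unit tangent of $\dr U_s$. The vector $\vec\kappa$ lies in the span of $\nu$ and $\nabla^T\psi$. We have $|\vec\kappa\cdot\nu|=|A(\xi,\xi)|$. Differentiating $\psi=s$ twice along the curve gives $\vec\kappa\cdot\nabla\psi=-\nabla^2\psi(\xi,\xi)$. Thus $|\vec\kappa\cdot\nabla^T\psi|\le|\nabla^2\psi|+|A||\nabla\psi|$, and
\[
|\vec\kappa|\,|\nabla^T\psi|\le|\nabla^2\psi|+2|A||\nabla\psi| .
\]
Now integrate \eqref{GBs} over $s>0$ and apply the co-area formula on $\Sigma$.
\end{proof}

\subsection{The regularized equation}

Sard's theorem is not available for $u$, so we approximate. Let $G$ be a bounded open set with $\overline G\subset\Omega$. For $\eps>0$ let $u_\eps$ minimize $\int_G(|\nabla w|^2+\eps^2)^{p/2}$ over $w\in u+W^{1,p}_0(G)$. It is smooth in $G$ and solves
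\begin{equation}\label{reg}
\Delta w+(p-2)\frac{\nabla^2w(\nabla w,\nabla w)}{|\nabla w|^2+\eps^2}=0 ,
\end{equation}
so it obeys the maximum principle. The interior $C^{1,\gamma}$ estimates of \cite{DiB,Le1,To} are uniform in $\eps$. Consequently, as $\eps\to0$,
\begin{equation}\label{conv}
u_\eps\to u\quad\text{in }C^1_{loc}(G)\text{ and in }C^\infty_{loc}(G\cap\{\nabla u\ne0\}).
\end{equation}

In this subsection $w$ is a smooth solution of \eqref{reg} in $G$, and $f=|\nabla w|$. On $\{f>0\}$ let $\nu=\nabla w/f$, and let $A$, $H=\diver\nu$ and $K$ refer to the level surfaces of $w$. \emph{From now on, integrals that involve these quantities or second derivatives are taken over the set where the gradient does not vanish.} We have
\begin{equation}\label{dec}
\Delta w=fH+\dr_\nu f,\qquad|\nabla^2w|^2=f^2|A|^2+2|\nabla^Tf|^2+(\dr_\nu f)^2 .
\end{equation}
So \eqref{reg} reads
\begin{equation}\label{defa}
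fH=-a\,\dr_\nu f,\qquad a=1+(p-2)\frac{f^2}{f^2+\eps^2}\in[1,p-1].
\end{equation}
Set
\[
Z=\nabla f-(\Delta w)\nu=\nabla^Tf+a\,(\dr_\nu f)\,\nu,\qquad
Q=\frac{Z\cdot\nabla f}f=\frac{|\nabla^Tf|^2+a(\dr_\nu f)^2}f .
\]

\begin{lemma}\label{Lsmooth}
Let $\chi$ and $\Phi\ge0$ be Lipschitz functions with compact support in $G$. Then
\begin{gather}
\int\chi^2\frac{|\nabla^2w|^2}f\le C\int|\nabla\chi|^2f,\label{hessw}\\
\int\Phi Q+\int Z\cdot\nabla\Phi\le2\int\Phi fK .\label{bochw}
\end{gather}
\end{lemma}

\begin{proof}
On $\{f>0\}$, Bochner's formula gives
\[
\Delta f=\frac{|\nabla^2w|^2-|\nabla f|^2}f+\dr_\nu\Delta w ,
\]
while $\diver((\Delta w)\nu)=\dr_\nu\Delta w+H\Delta w$. By \eqref{dec} and \eqref{defa},
\begin{equation}\label{divZ}
\diver Z=f(|A|^2-H^2)+\frac{|\nabla^Tf|^2}f-H\dr_\nu f=Q-2fK .
\end{equation}
Since $H^2\le2|A|^2$, we have $|A|^2-H^2\ge\delta|A|^2-\frac{1+\delta}2H^2$ for $0<\delta<1$. Therefore
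\[
f\diver Z\ge\delta f^2|A|^2+|\nabla^Tf|^2+a\Big(1-\frac{1+\delta}2a\Big)(\dr_\nu f)^2 .
\]
Because $a\le p-1<2$, a small choice of $\delta=\delta(p)$ yields
\begin{equation}\label{cordes}
\diver Z\ge c\,|\nabla^2w|^2/f .
\end{equation}

Fix a smooth nondecreasing function $\varrho$ that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. The vector field $\varrho(f/\sigma)Z$ is smooth in $G$. Integrating by parts and using $Z\cdot\nabla f\ge0$, we get
\[
\int\Phi\,\varrho(f/\sigma)\diver Z\le-\int\varrho(f/\sigma)\,Z\cdot\nabla\Phi .
\]
Let $\sigma\to0$. By \eqref{cordes} and the bound $|Z|\le C|\nabla^2w|$,
\begin{equation}\label{ibp}
\int\Phi\diver Z\le-\int Z\cdot\nabla\Phi<\infty .
\end{equation}
With $\Phi=\chi^2$, \eqref{cordes} and the Cauchy--Schwarz inequality give \eqref{hessw}. In particular $Q$ and $fK$ are locally integrable. Then \eqref{bochw} follows from \eqref{divZ} and \eqref{ibp}.
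\end{proof}

Estimates of the type \eqref{hessw} are known in greater generality; see \cite{DPZZ,Sa}.

\subsection{The weighted inequality}

We return to $u$ and $f=|\nabla u|$. For a function $\phi(x,t)$, we write $\nabla_x\phi$ and $\phi_t$ for its partial derivatives. Inside integrals they are evaluated at $(x,u(x))$.

\begin{proposition}\label{Pmain}
Let $u$ be admissible in a ball $O$. Then $u\in W^{2,2}_{loc}(\Omega)$, and
\begin{equation}\label{hess}
\int\chi^2\frac{|\nabla^2u|^2}f\le C\int|\nabla\chi|^2f
\end{equation}
for every Lipschitz function $\chi$ with compact support in $\Omega$.

Let $\phi\in C^2(O\times(0,\infty))$ be nonnegative and smooth in $x$. Assume that it vanishes for $x$ outside a compact subset of $O$, and also for $t$ small. Then
\begin{multline}\label{star}
\int\phi\,d\E-\frac{p-1}{3-p}\int\phi_{tt}\,u^qf^3\\
\le C\int\Big(u^q|\nabla_x\phi||\nabla^2u|+u^q|\nabla_x^2\phi|f
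+\big(u^q|\nabla_x\phi_t|+u^{q-1}|\nabla_x\phi|\big)f^2\Big).
\end{multline}
\end{proposition}

\begin{proof}
Apply \eqref{hessw} to $u_\eps$. By \eqref{conv} and Fatou's lemma we get \eqref{hess}. The gradients $\nabla u_\eps$ are locally bounded, and $\nabla^2u_\eps=0$ almost everywhere on $\{\nabla u_\eps=0\}$. So $u_\eps$ is bounded in $W^{2,2}_{loc}(G)$, and $u\in W^{2,2}_{loc}(\Omega)$. For Borel subsets $F$ of a fixed compact subset of $G$ we also get
\begin{equation}\label{UI}
\int_F|\nabla^2u_\eps|\le C'\Big(\int_F|\nabla u_\eps|\Big)^{1/2},
\end{equation}
with $C'$ independent of $F$ and of small $\eps$.

\ms\noindent{\bf Step 1: the level surfaces have no compact component.}
Choose a ball $B$ with $\overline B\subset O$, and $\tau>0$, such that $\phi(x,t)=0$ unless $x$ lies in a compact subset of $B$ and $t\ge2\tau$. Let $G'=B\cap\{u>\tau\}$, and choose $G\supset\overline{G'}$. Take $\eps$ so small that $|u_\eps-u|<\tau/2$ on $\overline{G'}$. Let $t\ge2\tau$ be a regular value of $u_\eps$, and set $\Sigma_t=G'\cap\{u_\eps=t\}$. Then $u>3\tau/2$ on $\Sigma_t$, so $\Sigma_t\cap\supp\phi(\cdot,t)$ is compact.

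Suppose that $\Sigma_t$ has a compact component. This component is the boundary of a bounded open set $V$, and $\overline V\subset B$ because $B$ is convex. Since $u>0$ on $\dr V$, the set $\Gamma\cap V$ is compact and relatively open in $\Gamma$. Hence it is empty. The minimum principle now gives $u>\tau$ on $\overline V$, so $\overline V\subset G'$. By the maximum principle $u_\eps=t$ in $V$. This is impossible because $t$ is a regular value. Thus Lemma \ref{LGB} applies to $\Sigma_t$.

\ms\noindent{\bf Step 2: integration over the levels.}
Set $W(x,t)=t^q\phi(x,t)$. The function $\Phi(x)=W(x,u_\eps(x))$ on $G'$ is supported in a compact subset of $G'$ that does not depend on $\eps$. In this step, until we pass to the limit, $f$, $\nu$, $a$, $Q$ and $K$ refer to $u_\eps$. By Sard's theorem, the co-area formula, Lemma \ref{LGB}, and $f|A|\le|\nabla^2u_\eps|$,
\[
\int\Phi fK=\int_{2\tau}^\infty\int_{\Sigma_t}W(\cdot,t)K\,dt
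\le C\int\big(|\nabla_xW||\nabla^2u_\eps|+|\nabla_x^2W|f\big).
\]
Also $Z\cdot\nabla\Phi=Z\cdot\nabla_xW+aW_tf\dr_\nu f$. So \eqref{bochw} gives
\[
\int WQ+\int aW_tf\dr_\nu f\le C\int\big(|\nabla_xW||\nabla^2u_\eps|+|\nabla_x^2W|f\big).
\]
Let $\eps\to0$. By \eqref{conv}, all integrands converge pointwise on $\{\nabla u\ne0\}$, where $a\to p-1$. We use Fatou's lemma for the first integral. By \eqref{UI}, the other integrands are uniformly integrable, and their integrals over $\{\nabla u=0\}$ tend to $0$. We obtain, now for $u$ itself,
\begin{equation}\label{Wineq}
\int WQ+(p-1)\int W_tf\dr_\nu f\le C\int\big(|\nabla_xW||\nabla^2u|+|\nabla_x^2W|f\big),
\end{equation}
with $Q=(|\nabla^Tf|^2+(p-1)(\dr_\nu f)^2)/f$.

\ms\noindent{\bf Step 3: completing the square.}
We have $\nabla^Tg=u^q\nabla^Tf$ and $\dr_\nu g=u^q(\dr_\nu f+qf^2/u)$. Hence
\[
e:=\frac{|\nabla^Tg|^2+(p-1)(\dr_\nu g)^2}g
=u^qQ+(p-1)\big(2qu^{q-1}f\dr_\nu f+q^2u^{q-2}f^3\big).
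\]
Set $Y(x,t)=t^q\phi_t-qt^{q-1}\phi$. The left-hand side of \eqref{Wineq} equals
\begin{equation}\label{LHS}
\int\phi\,e+(p-1)\int\big(Yf\dr_\nu f-q^2u^{q-2}\phi f^3\big).
\end{equation}
The vector field $f\nabla u$ lies in $W^{1,2}_{loc}(\Omega)$. Its divergence vanishes almost everywhere on $\{f=0\}$. On $\{f>0\}$ it equals $2f\dr_\nu f+f^2H=(3-p)f\dr_\nu f$. Therefore
\[
\int Yf\dr_\nu f=-\frac1{3-p}\int\big(Y_tf^3+f\nabla u\cdot\nabla_xY\big).
\]
Now $Y_t=t^q\phi_{tt}-q(q-1)t^{q-2}\phi$, and $q(q-1)=(3-p)q^2$ by \eqref{defq}. So the terms in $u^{q-2}\phi f^3$ cancel, and \eqref{LHS} equals
\[
\int\phi\,e-\frac{p-1}{3-p}\int\phi_{tt}u^qf^3-\frac{p-1}{3-p}\int f\nabla u\cdot\nabla_xY .
\]
Since $e\ge|\nabla g|^2/g$, this proves \eqref{star}.
\end{proof}

\section{Square function and packing estimates}\label{S4}

We prove Theorem \ref{TD} by choosing $\phi$ in \eqref{star} as a sum of blocks, one for each ball. Set
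\[
h(t)=(1-\sqrt t)_+,\qquad\eta=h^4 .
\]
Then $\eta\in C^2((0,\infty))$, and
\begin{equation}\label{eta}
|\eta'(t)|=2t^{-1/2}h^3,\qquad\eta''(t)=t^{-3/2}h^2\,(h+3\sqrt t)\ge t^{-3/2}h^2 .
\end{equation}

\subsection{A single block}

For $w$ admissible in $B(0,2)$, write $h=h(w)$ and define
\begin{align*}
M(w)&=\int\zeta^4h^2w^{q-3/2}|\nabla w|^3,\\
R(w)&=\int\big(\zeta^3h^4w^q|\nabla^2w|+\zeta^2h^4w^q|\nabla w|+\zeta^3h^3w^{q-1}|\nabla w|^2\big).
\end{align*}
Both integrals are taken over $\{0<w<1\}$. The first will be the gain from a block, and the second the error.

\begin{lemma}\label{Lblock}
We have
\[
R(w)\le C(1+M(w))^{2/3}\quad\text{and}\quad\omega_w(B(0,1))\le C(1+M(w))^{p/3}.
\]
\end{lemma}

\begin{proof}
The second estimate follows from \eqref{tb} and H\"older's inequality, because $h^2w^{q-3/2}\ge c$ where $1/4<w<1/2$.

For the first, set $X=\zeta w^{-1/2}|\nabla w|$ and $d\mu=\zeta h^2w^q\,dx$ on $\{0<w<1\}$. The mass of $\mu$ is at most $C$, and $M(w)=\int X^3d\mu$. The last two terms of $R(w)$ are at most $\int X\,d\mu$ and $\int X^2d\mu$, so H\"older's inequality takes care of them.

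For the remaining term let $\chi=\zeta^2h^2w^{q/2+1/4}$. On $\{0<w<1\}$,
\[
|\nabla\chi|\le C\zeta h^2w^{q/2+1/4}+C\zeta^2h\,w^{q/2-3/4}|\nabla w| .
\]
Apply \eqref{hess} to $(\chi-\sigma)_+$ and let $\sigma\to0$. This gives
\[
\int\chi^2\frac{|\nabla^2w|^2}{|\nabla w|}\le C\int(X+X^3)\,d\mu\le C(1+M(w)).
\]
By the Cauchy--Schwarz inequality,
\[
\int\zeta^3h^4w^q|\nabla^2w|
\le\Big(\int\chi^2\frac{|\nabla^2w|^2}{|\nabla w|}\Big)^{1/2}\Big(\int\zeta^2h^4w^{q-1/2}|\nabla w|\Big)^{1/2}.
\]
The last integral is at most $\int X\,d\mu\le C(1+M(w))^{1/3}$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{TD}}

By Lemma \ref{Llower} and \eqref{defq},
\[
\sup_{B(x,4r)}u^{q+1}\le C\big(r^{p-3}\omega(B(x,10r))\big)^q=C\,r\,\theta(x,10r)^q .
\]
In view of \eqref{scaling}, it is enough to prove the following statement. \emph{Let $u\le1$ be admissible in $B(0,2)$, and let $B(x_i,2r_i)$, $1\le i\le N$, be disjoint balls in $B(0,1)$. Then}
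\begin{equation}\label{goal}
\E(B(0,1))+\sum_{i=1}^Nr_i^{1-q}\omega(B(x_i,r_i))^q\le C .
\end{equation}

\ms\noindent{\bf Step 1: a reduction.}
It suffices to prove \eqref{goal} for $(u-\tau)_+$ with $\tau>0$, which is admissible by Lemma \ref{Ltop}. Indeed, as $\tau\to0$ the measures converge weakly by Lemma \ref{Lcomp}, so the sum is lower semicontinuous. The same holds for $\E(B(0,1))$ by Fatou's lemma.

So we may assume that $f$ is bounded on $\Omega\cap\supp\zeta$. Using \eqref{ta} in finitely many small balls, we then get
\begin{equation}\label{layer}
\int_{\supp\zeta\cap\{0<u<\sigma\}}f^3\le C'\sigma\quad\text{for }0<\sigma\le1 .
\end{equation}
Here and in Step 3, $C'$ may depend on $u$ and on the balls, but not on $\sigma$. We also discard the balls for which $\omega(B(x_i,r_i))=0$.

\ms\noindent{\bf Step 2: the weight.}
Let $L=L(p)$ be a large constant, to be chosen in Step 4. For $1\le i\le N$ define $t_i>0$ by
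\[
t_i^{p-1}=L^{-1}r_i^{p-3}\omega(B(x_i,r_i)).
\]
Also put $x_0=0$, $r_0=1$ and $t_0=4$. For $0\le i\le N$ let $w_i(y)=u(x_i+r_iy)/t_i$, which is admissible in $B(0,2)$. By \eqref{scaling} and \eqref{defq},
\begin{equation}\label{ti}
\omega_{w_i}(B(0,1))=L\quad\text{and}\quad t_i^{q+1}=L^{-q}r_i^{1-q}\omega(B(x_i,r_i))^q\quad\text{for }i\ge1 .
\end{equation}
Each $M(w_i)$ is finite, by \eqref{layer} and because $q-3/2>-1$. Set
\[
\phi(x,t)=\zeta(x)^4\Big(3-\eta\Big(\frac t{t_0}\Big)\Big)-\sum_{i=1}^N\zeta\Big(\frac{x-x_i}{r_i}\Big)^4\eta\Big(\frac t{t_i}\Big).
\]
The terms of the sum have disjoint supports in $B(0,1)$. So $\phi\ge0$ everywhere, and $\phi\ge1$ for $x\in B(0,1)$. Moreover $\phi_{tt}\le0$. By \eqref{eta} and a change of variables in each term,
\begin{equation}\label{gain}
-\int_\Omega\phi_{tt}\,u^qf^3\ge\sum_{i=0}^Nt_i^{q+1}M(w_i).
\end{equation}
In the same way, the right-hand side of \eqref{star}, computed for this $\phi$, is at most
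\begin{equation}\label{loss}
C\sum_{i=0}^Nt_i^{q+1}R(w_i).
\end{equation}
For the term $i=0$ we use here that $w_0\le1/4$, so that $3-\eta(w_0)\le48\,h(w_0)^4$.

\ms\noindent{\bf Step 3: cutting off near $t=0$.}
The function $\phi$ does not vanish for small $t$. We therefore apply \eqref{star} to $\phi^\sigma=\varrho(t/\sigma)\phi$, with $\varrho$ as in the proof of Lemma \ref{Lsmooth}. For $0<t\le1$ we have $|\phi|+|\nabla_x\phi|\le C'$ and $|\phi_t|\le C't^{-1/2}$. Hence
\[
|\phi^\sigma_{tt}-\varrho(t/\sigma)\phi_{tt}|\le C'\sigma^{-2}\mathbf 1_{\{t<\sigma\}},\qquad
|\nabla_x\phi^\sigma_t|\le|\nabla_x\phi_t|+C'\sigma^{-1}\mathbf 1_{\{t<\sigma\}} .
\]
By \eqref{layer} and the boundedness of $f$, the additional terms in \eqref{star} are at most $C'\sigma^{q-1}$. They tend to $0$ with $\sigma$, because $q>1$. The two main terms on the left of \eqref{star} have nonnegative integrands, so Fatou's lemma applies to them. Combining this with \eqref{gain}, \eqref{loss} and Lemma \ref{Lblock}, we find
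\begin{equation}\label{final}
\E(B(0,1))+\sum_{i=0}^Nt_i^{q+1}\Big(M(w_i)-C_1(1+M(w_i))^{2/3}\Big)\le0,
\end{equation}
where $C_1$ depends only on $p$. In particular it does not depend on $L$.

\ms\noindent{\bf Step 4: conclusion.}
The function $s\mapsto s-C_1(1+s)^{2/3}$ is bounded below on $[0,\infty)$, so the term $i=0$ in \eqref{final} is at least $-C$. The same function is at least $1$ for $s\ge s_0(p)$. By \eqref{ti} and Lemma \ref{Lblock}, we can choose $L=L(p)$ so that $M(w_i)\ge s_0$ for all $i\ge1$. Then \eqref{final} gives
\[
\E(B(0,1))+\sum_{i=1}^Nt_i^{q+1}\le C .
\]
By \eqref{ti} this is \eqref{goal}. \qed

\section{From the packing estimate to absolute continuity}\label{S5}

\begin{proof}[Proof of Theorem \ref{TA}]
By scaling we may assume that $r=1$ and $\omega(B(x,10))=1$. For $\lambda>0$ let
\[
G_\lambda=\{y\in B(x,1):\ \theta(y,s)>\lambda\text{ for some }s\in(0,1/2]\}.
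\]
We first show that
\begin{equation}\label{weak}
\omega(G_\lambda)\le C\lambda^{1-q}.
\end{equation}
We may assume that $\lambda\ge20$. For $y\in G_\lambda$, every radius $s\le1/2$ with $\theta(y,s)>\lambda$ is smaller than $1/\lambda$. Choose such a radius $s(y)$ that exceeds half of their supremum. Then $10s(y)\le1/2$ and $\theta(y,10s(y))\le\lambda$.

Vitali's lemma gives points $y_i\in G_\lambda$, with radii $s_i=s(y_i)$, such that the balls $B(y_i,2s_i)$ are disjoint and the balls $B(y_i,10s_i)$ cover $G_\lambda$. Theorem \ref{TD} yields $\lambda^q\sum s_i\le C$. Thus $\omega(G_\lambda)\le10\lambda\sum s_i\le C\lambda^{1-q}$, which is \eqref{weak}.

Now cover $E$ by sets $E_j$ with $\sum\diam E_j\le b$, where $b>\H^1_\infty(E)$. We may assume that $b<1/4$, since \eqref{content} is trivial when $\H^1_\infty(E)\ge1/4$. If $E_j$ meets $E\sm G_\lambda$, then $\omega(E_j)\le\lambda\diam E_j$. Hence $\omega(E)\le\lambda b+C\lambda^{1-q}$. The choice $\lambda=b^{2-p}$ gives $\omega(E)\le Cb^{3-p}$. Let $b$ tend to $\H^1_\infty(E)$.
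\end{proof}

Set $\Theta(y)=\limsup_{s\to0}\theta(y,s)$. By \eqref{weak}, $\Theta$ is finite $\omega$-almost everywhere. We need a little more.

\begin{lemma}\label{LLq}
If $u$ is admissible in $O$, $x\in\Gamma$ and $B(x,10r)\subset O$, then
\[
\int_{B(x,r)}\Theta^{q-1}d\omega\le C\,r\,\theta(x,10r)^q .
\]
\end{lemma}

\begin{proof}
For finitely many integers $j$, take compact sets $F_j\subset B(x,r)\cap\{2^j<\Theta\le2^{j+1}\}$. They are at positive distance from each other. Each $y\in F_j$ has arbitrarily small radii $s$ with $\theta(y,s)>2^j$ and $\theta(y,10s)\le2^{j+2}$. By Vitali's lemma we find such balls $B(y_{j,i},s_{j,i})$ with the following properties: their doubles are disjoint, also for different $j$, and lie in $B(x,2r)$; and the balls $B(y_{j,i},10s_{j,i})$ cover $F_j$. Then
\[
\sum_j2^{j(q-1)}\omega(F_j)\le C\sum_{j,i}2^{jq}s_{j,i}\le C\sum_{j,i}s_{j,i}\,\theta(y_{j,i},s_{j,i})^q .
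\]
We conclude by Theorem \ref{TD} and the inner regularity of $\omega$.
\end{proof}

\section{Tangent points and rectifiability}\label{S6}

We use two results from geometric measure theory. Let $\mu$ be a Radon measure, $F$ a Borel set, and $\lambda>0$. The first result is the density theorem \cite[Theorem 6.9]{Ma}:
\begin{align}
\limsup_{s\to0}s^{-1}\mu(B(y,s))\ge\lambda\ \text{ on }F&\ \Longrightarrow\ \lambda\H^1(F)\le C\mu(F),\label{D1}\\
\limsup_{s\to0}s^{-1}\mu(B(y,s))\le\lambda\ \text{ on }F&\ \Longrightarrow\ \mu(F)\le C\lambda\H^1(F).\label{D2}
\end{align}
The second is the Marstrand--Mattila criterion \cite[Theorem 16.7]{Ma}. Suppose that at $\mu$-almost every point the lower and upper $1$-densities of $\mu$ are positive and finite, and every tangent measure is a multiple of $\H^1$ on some line. Then $\mu$ is $1$-rectifiable, and at $\mu$-almost every point the line is the same for all tangent measures.

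\subsection{Solutions with no energy}

\begin{lemma}\label{Lrigid}
Let $V$ be a ball or $\R^3$. Let $u\ge0$ be continuous in $V$ and $p$-harmonic in $\{u>0\}$. Assume that $u$ has a zero but does not vanish identically, and that $\nabla g=0$ on $\{u>0,\ \nabla u\ne0\}$. Then $u^{q+1}$ is a positive multiple of the distance to a line.
\end{lemma}

\begin{proof}
Let $U$ be a component of $\{u>0\}$. Since $u$ vanishes on the nonempty set $V\cap\dr U$, it is not constant in $U$. The function $g$ is continuous in $U$ and locally constant where it is positive. So it is a positive constant in $U$, and after multiplying $u$ by a constant we have $|\nabla D|=1$ in $U$.

Thus $D$ is smooth in $U$, and \eqref{eqD} becomes $\Delta D=1/D$. Bochner's formula gives $|\nabla^2D|^2=-\nabla D\cdot\nabla\Delta D=1/D^2$. As $\nabla^2D\,\nabla D=0$, the eigenvalues of $\nabla^2D$ are $0$, $0$ and $1/D$. Hence
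\[
P=\nabla^2(D^2/2)=\nabla D\otimes\nabla D+D\,\nabla^2D
\]
is an orthogonal projection of rank two.

Differentiating $P^2=P$ gives $P(\dr_jP)P=(I-P)(\dr_jP)(I-P)=0$. So the symmetric trilinear form $\nabla^3(D^2)$ vanishes whenever two of its arguments lie in the same eigenspace of $P$. There are only two eigenspaces, so this form is zero and $P$ is constant.

Therefore $D^2=Py\cdot y+2b\cdot y+b_0$ in $U$, for a vector $b$ and a number $b_0$. The identity $|\nabla(D^2/2)|^2=D^2$ forces $Pb=b$ and $b_0=|b|^2$. That is, $D=\dist(\cdot,\ell)$ in $U$, where $\ell=-b+\ker P$. Finally $V\cap\dr U\subset\ell$ and $V\sm\ell$ is connected, so $U=V\sm\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{TB}}

Let $S=\{x\in\Gamma:0<\Theta(x)<\infty\}$. We know that $\Theta<\infty$ $\omega$-almost everywhere. By \eqref{D2}, $\omega$ vanishes on every subset of $\{\Theta=0\}$ of $\sigma$-finite length. So part (2) will follow once we show that $\omega(S\sm T)=0$. This is done in Steps 1 and 2.

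\ms\noindent{\bf Step 1: the lower density is positive $\omega$-almost everywhere on $S$.}
Fix $\lambda>0$ and let $F=\{x\in\Gamma:\Theta(x)>\lambda\}$. For $\omega$-almost every $x\in F$ and all small $r$ we have $\omega(B(x,r))\le2\omega(F\cap B(x,r))$. By \eqref{D1},
\[
\H^1_\infty(F\cap B(x,r))\le C\lambda^{-1}\omega(B(x,r)).
\]
Theorem \ref{TA} then gives $\theta(x,r)\le C(\theta(x,r)/\lambda)^{3-p}\theta(x,10r)$, or equivalently
\[
\frac{\theta(x,r)}\lambda\le\Big(C\,\frac{\theta(x,10r)}\lambda\Big)^q .
\]
Since $q>1$, there is $c_0>0$ such that $\theta(x,10r)\le c_0\lambda$ implies $\theta(x,r)\le\frac12\theta(x,10r)$. If $\theta(x,r)\le c_0\lambda$ for one small $r$, iteration gives $\Theta(x)=0$, which is false. Hence $\liminf_{r\to0}\theta(x,r)\ge c_0\lambda$.

\ms\noindent{\bf Step 2: blow-ups.}
By Theorem \ref{TD}, $\E$ is finite in a neighborhood of each point of $\Gamma$. Also $\E(\Gamma)=0$. So \eqref{D1} gives
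\begin{equation}\label{noenergy}
\lim_{r\to0}r^{-1}\E(B(x,r))=0
\end{equation}
for $\H^1$-almost every $x\in\Gamma$. By Theorem \ref{TA}, this also holds $\omega$-almost everywhere.

Fix $x\in S$ where \eqref{noenergy} holds and the lower density is positive. Set $u_r(y)=r^{-1/(q+1)}u(x+ry)$. By \eqref{scaling},
\[
\omega_{u_r}(F)=r^{-1}\omega(x+rF),\qquad\E_{u_r}(F)=r^{-1}\E(x+rF).
\]
Lemma \ref{Llower} shows that $u_r$ is locally bounded, uniformly as $r\to0$. By Lemma \ref{Lcomp}, every sequence $r_j\to0$ has a subsequence along which $u_{r_j}\to u_\infty$ locally uniformly in $\R^3$, and $\omega_{u_{r_j}}\to\omega_{u_\infty}$.

The limit vanishes at $0$. It does not vanish identically, because the lower density is positive. By \eqref{noenergy} and the smooth convergence in Lemma \ref{Lcomp}, it satisfies the assumptions of Lemma \ref{Lrigid}. So $u_\infty^{q+1}$ is a multiple of $\dist(\cdot,\ell)$ for a line $\ell\ni0$. By translation invariance, $\omega_{u_\infty}$ is a positive multiple of $\H^1|_\ell$.

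Since the densities of $\omega$ at $x$ are positive and finite, every tangent measure of $\omega$ at $x$ is a multiple of such a limit. At $\omega$-almost every point of a Borel set, $\omega$ and its restriction to this set have the same densities and tangent measures. We may therefore apply the Marstrand--Mattila criterion to the restrictions of $\omega$ to compact subsets of $S$. It shows that, for $\omega$-almost every $x\in S$, the line $\ell=\ell_x$ does not depend on the sequence.

Such a point $x$ lies in $T$. Otherwise there are $y_j\in\Gamma\sm\{x\}$ tending to $x$ such that $\dist(y_j-x,\ell_x)/|y_j-x|$ is bounded below. The choice $r_j=|y_j-x|$ then produces a limit $u_\infty$ with a zero outside $\ell_x$, which is impossible. This proves part (2).

\ms\noindent{\bf Step 3: the density on $T$.}
The measure $\H^1|_T$ is $\sigma$-finite, and $\omega|_T\ll\H^1|_T$ by Theorem \ref{TA}. So the density $k$ exists. By \eqref{D2}, $k\le C\Theta$ almost everywhere on $T$. Hence
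\[
\int_{T\cap B(x,r)}k^qd\H^1=\int_{T\cap B(x,r)}k^{q-1}d\omega\le C\int_{B(x,r)}\Theta^{q-1}d\omega,
\]
and \eqref{RH} follows from Lemma \ref{LLq}.

\ms\noindent{\bf Step 4: $\H^1|_T\ll\omega$.}
For a unit vector $v$ let $\pi(y)=y\cdot v$. For $\rho>0$, let $T_{v,\rho}$ be the set of $z\in\Gamma$ such that $B(z,\rho)\subset O$ and
\begin{equation}\label{cone}
|y-z|\le\sqrt2\,|\pi(y)-\pi(z)|\quad\text{for all }y\in\Gamma\cap B(z,\rho).
\end{equation}
Countably many of these closed sets cover $T$. If the claim fails, there is thus a compact set $E\subset T_{v,\rho}$ with $\diam E<\rho/2$, $\H^1(E)>0$ and $\omega(E)=0$. By \eqref{cone}, $\pi(E)$ has positive Lebesgue measure. Choose $x\in E$ such that $\pi(x)$ is a density point of $\pi(E)$.

Let $r$ be small and let $y\in\Gamma\cap B(x,r)\sm E$. By \eqref{cone}, $\pi(y)\notin\pi(E)$. So $\pi(y)$ lies in a component $I$ of $\R\sm\pi(E)$. Because $\pi(x)$ is a density point, all the intervals $I$ obtained in this way lie in $(\pi(x)-2r,\pi(x)+2r)$, and their total length is $o(r)$. If $z_I\in E$ projects to an endpoint of $I$, then $|y-z_I|\le\sqrt2|I|$ by \eqref{cone}. Therefore
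\[
\H^1_\infty(\Gamma\cap B(x,r)\sm E)=o(r).
\]
Since $\omega(E)=0$, Theorem \ref{TA} gives $\omega(B(x,r))\le o(1)\,\omega(B(x,10r))$. It follows that $\omega(B(x,r))=O(r^N)$ for every $N$.

On the other hand, take a unit vector $v'\perp v$. By \eqref{cone}, $B(x+sv',s/2)\subset\Omega$ for $0<s<\rho/2$. A Harnack chain gives $u(x+sv')\ge s^{N_0}$ for some $N_0$ and all small $s$. This contradicts Lemma \ref{Llower}, and the proof of Theorem \ref{TB} is complete. \qed

\begin{proof}[Proof of Corollary \ref{FMR}]
The function $u$ is admissible in every small ball centered on $\Gamma$. A continuum of finite length is rectifiable \cite[Chapter 3]{Fa}, so it has an approximate tangent line at $\H^1$-almost every point. By connectedness, $\H^1(\Gamma\cap B(y,s))\ge s$ for $y\in\Gamma$ and $s<\frac12\diam\Gamma$. This lower bound makes every approximate tangent a true tangent. So $\H^1(\Gamma\sm T)=0$, and Theorems \ref{TA} and \ref{TB} give the result.
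\end{proof}

\section{Dimension on non-flat continua}\label{S7}

Write $\delta(y)=\dist(y,\Gamma)$. We first show that a ball where $\Gamma$ is not flat carries a definite amount of energy.

\begin{lemma}\label{Lnonflat}
For $\beta_0>0$ and $\gamma>0$ there is $\kappa=\kappa(p,\beta_0,\gamma)\in(0,1)$ such that the following holds. If $u$ is admissible in $B(x,10r)$, $x\in\Gamma$ and $\beta(x,r)\ge\beta_0$, then
\[
r\,\theta(x,r)^q\le\gamma\,r\,\theta(x,10r)^q+\kappa^{-1}\E\big(B(x,2r)\cap\{\delta>\kappa r\}\big).
\]
\end{lemma}

\begin{proof}
Suppose that the estimate fails along a sequence $\kappa_j\to0$. Normalize the corresponding functions $u_j$ so that $x=0$, $r=1$ and $\omega_{u_j}(B(0,10))=1$. Then $\omega_{u_j}(B(0,1))$ is bounded below, and the energy of $u_j$ in $B(0,2)\cap\{\delta_j>\kappa_j\}$ is at most $\kappa_j$. Here $\delta_j$ is the distance to $\{u_j=0\}$.

By Lemmas \ref{Llower} and \ref{Lcomp}, a subsequence converges in $B(0,2)$. The limit $u$ satisfies $u(0)=0$ and $\omega_u(\overline B(0,1))>0$. Each compact subset of $\{u>0\}$ lies in $\{\delta_j>\kappa_j\}$ for large $j$. So Lemma \ref{Lrigid} applies, and the zero set of $u$ lies in a line. By uniform convergence, the numbers $\beta(0,1)$ of the sets $\{u_j=0\}$ tend to $0$. This is a contradiction.
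\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}]
All radii below are small enough, depending on $\Gamma$, $O$ and $r_0$. In particular $u$ is admissible in the balls that we use. For each $r$ choose a maximal $r$-separated subset $\{x_i\}$ of $\Gamma$, and set
\[
\Lambda(r)=\sum_ir\,\theta(x_i,r)^q,\qquad\Psi(r)=\E(\{\delta\le r\}).
\]
The balls $B(x_i,r)$ cover $\Gamma$, and the balls $B(x_i,11r)$ have bounded overlap. Therefore
\begin{equation}\label{net}
\sum_ir\,\theta(x_i,10r)^q\le C\Lambda(r)<\infty .
\end{equation}
The balls $B(x_i,2r)$ cover $\{\delta\le r\}$. So Theorem \ref{TD} and \eqref{net} give $\Psi(r)\le C\Lambda(r)$.

Next we sum the estimate of Lemma \ref{Lnonflat} over $i$. We choose $\gamma=\gamma(p)$ so small that, by \eqref{net}, the first term on the right can be absorbed. This gives
\[
\Lambda(r)\le C\kappa^{-1}\big(\Psi(2r)-\Psi(\kappa r)\big).
\]
Hence $\Psi(\kappa r)\le\Psi(r)\le C_2(\Psi(2r)-\Psi(\kappa r))$, with $C_2=C_2(p,\beta_0)$. Equivalently,
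\[
\Psi(\kappa r)\le\frac{C_2}{1+C_2}\,\Psi(2r).
\]
Iteration yields $\Psi(r)=O(r^{\eps_0})$ for some $\eps_0=\eps_0(p,\beta_0)>0$. Then $\Lambda(r)=O(r^{\eps_0})$ as well.

Take $\eps=\eps_0/(2(q-1))$. If $y\in\Gamma$ and $\theta(y,r)>r^\eps$, then $y$ lies in a ball $B(x_i,r)$ with $\theta(x_i,10r)>r^\eps/10$. By \eqref{net},
\[
\omega\big(\{y\in\Gamma:\theta(y,r)>r^\eps\}\big)\le Cr^{-\eps(q-1)}\sum_ir\,\theta(x_i,10r)^q=O(r^{\eps_0/2}).
\]
Apply the Borel--Cantelli lemma with $r=2^{-j}$. For $\omega$-almost every $y$ we get $\omega(B(y,s))\le(2s)^{1+\eps}$ for all small $s$. Thus $\omega\ll\H^{1+\eps}$.
\end{proof}

\end{document}
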